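# A (2+ε)-Approximation for Feedback Vertex Set in Fully Dynamic Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an arbitrary vertex-weighted graph on $n$ vertices that changes by edge insertions and deletions. We give a deterministic data structure that maintains a $(2+\varepsilon)$-approximation of the minimum weight of a feedback vertex set of $G$, and reports a solution of this quality on request. The worst-case update time is $O(\log^3 n+\varepsilon^{-1}\log^2 n)$, however large the optimum is. For unit weights, a $(2+\varepsilon)$-approximate solution can be kept at all times. The ratio matches, up to $\varepsilon$, the best one known for static graphs. Earlier dynamic data structures either spend time exponential in the optimum or require $G$ to exclude a topological minor.

The same method maintains a constant-factor approximation for Planar $\mathcal F$-Deletion on arbitrary graphs, with worst-case update time $O_{\mathcal F}(\log^3 n)$.

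## 1 Introduction

We study approximation algorithms for fully dynamic graphs. The vertex set and the nonnegative vertex weights $w$ are fixed, and an update inserts or deletes one edge. A *feedback vertex set* is a set of vertices meeting every cycle, and $\mathrm{fvs}(G,w)$ is the least weight of such a set. Computing this number is NP-hard, but it can be approximated within factor 2, as shown by Bafna, Berman and Fujito [2] and by Becker and Geiger [4]. Our goal is to keep essentially this guarantee after every update, in polylogarithmic time.

For the simpler Vertex Cover problem, deterministic $(2+\varepsilon)$-approximations with polylogarithmic update time have been known for a decade [6, 7]. These algorithms are local: an edge is a single constraint, and it involves two vertices. In Feedback Vertex Set, one inserted edge can close exponentially many cycles, and they may be long.

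Dynamic Feedback Vertex Set has so far been studied mostly with the solution size $k$ as a parameter. After the work of Iwata and Oka [16] on graphs of bounded degree, Alman, Mnich and Vassilevska Williams [1] obtained amortized update time $2^{O(k\log k)}\log n$. Majewski, Pilipczuk and Sokołowski [20] showed how to maintain every $\mathsf{CMSO}_2$ property of graphs with bounded feedback vertex number. Korhonen [18] improved the bound of [1] to $2^{O(k)}\log n$. None of these bounds is useful once $k$ is superlogarithmic.

For unbounded $k$, the closest result is due to Bertram, Haun, Jensen and Korhonen [5]. Their dynamic kernels give a constant-factor approximation for the unweighted problem in logarithmic amortized time, on planar graphs and more generally on classes excluding a topological minor. On general graphs, we know of no earlier constant-factor approximation with subpolynomial update time, even with unit weights, randomization and amortization.

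**Our contribution.** We resolve the problem for general weighted graphs.

**Theorem 1.1.** *Let $0<\varepsilon\le1$. There is a deterministic data structure that, for a fully dynamic $n$-vertex graph $G$ with fixed vertex weights $w$, maintains*

- *a number $\lambda$ with $\lambda\le \mathrm{fvs}(G,w)\le(2+\varepsilon)\lambda$, and*
- *a feedback vertex set $Z$ with $w(Z)\le 8\,\mathrm{fvs}(G,w)$.*

*The worst-case update time is $O(\log^3 n+\varepsilon^{-1}\log^2 n)$. A query $\mathsf{Report}$ returns a feedback vertex set of weight at most $(2+\varepsilon)\,\mathrm{fvs}(G,w)$ in time $O(\varepsilon^{-1}(|Z|+1)\log n)$. It can be run on a snapshot while updates continue. Initialization on a graph with $m$ edges takes time $O((n+m)\log^2n)$.*

The set $Z$ is held in a search tree, and an update may switch to a tree prepared in the background. Thus we do not bound the number of vertices by which $Z$ changes in a single update.

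Neither the ratio nor the update time can be improved by much. Completing every edge to a triangle with a new vertex reduces Vertex Cover to Feedback Vertex Set. So a constant ratio below 2 is NP-hard under the Unique Games Conjecture [17], and a recent preprint [22] states this hardness unconditionally. Further, any finite ratio lets one detect whether an edge inserted into a forest closes a cycle. This takes time $\Omega(\log n)$ per operation in the cell-probe model [24].

Our starting point is the construction of Majewski et al. [20]. They keep a sequence of ever simpler graphs, obtained by alternately contracting tree-like parts, called *ferns*, and removing vertices of high degree. A choice of removed vertices stays valid for a number of updates proportional to the size of the contracted graph, so it can be recomputed in the background. We use the same alternation, but each of our layers halves the size of the graph, where theirs lowers $k$ by one. Section 2 explains what this change requires.

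**Applications.** For unit weights, the query $\mathsf{Report}$ is fast enough for the periodic recomputation technique of Gupta and Peng [15].

**Theorem 1.2.** *For $0<\varepsilon\le1$, one can deterministically maintain a $(2+\varepsilon)$-approximate minimum feedback vertex set of a fully dynamic unweighted graph, with worst-case update time $O(\log^3n+\varepsilon^{-2}\log n)$.*

*Proof.* Use Theorem 1.1 with accuracy $\gamma=\varepsilon/21$, and run $\mathsf{Report}$ once at initialization. Divide time into phases. A phase lasts $1+\lfloor\gamma|Z|/8\rfloor$ updates, where $Z$ is taken at its start. During the phase we run $\mathsf{Report}$ on the snapshot from its start, at cost $O(\gamma^{-2}\log n)$ per update. To the result we add one end of every edge inserted since that snapshot. This set is the solution during the next phase. As an exception, whenever $|Z|\le8/\gamma$ we present the result of a fresh $\mathsf{Report}$.

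Suppose the exception does not apply, so the current optimum $k$ exceeds $1/\gamma$. Let $a$ be the age of the snapshot in use. An update changes the optimum by at most one, so $a\le 2+2\gamma(k+a)$, which gives $a\le5\gamma k$. The solution has size at most $(2+\gamma)(k+a)+a\le(2+21\gamma)k$. ∎

The method extends beyond cycles. Fix a finite family $\mathcal F$ of graphs that contains a planar graph. In Planar $\mathcal F$-Deletion we seek the least number $\mathrm{opt}_{\mathcal F}(G)$ of vertices whose removal leaves no member of $\mathcal F$ as a minor. This includes deletion to any fixed treewidth, pathwidth or treedepth.

**Theorem 1.3.** *For every such $\mathcal F$ there are a constant $c$ and a deterministic data structure that, for an arbitrary fully dynamic graph $G$, maintains a number between $\mathrm{opt}_{\mathcal F}(G)$ and $c\cdot\mathrm{opt}_{\mathcal F}(G)$. The worst-case update time is $O_{\mathcal F}(\log^3n)$.*

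**Related work.** Several other ingredients come from earlier papers. Our weight reductions follow the local-ratio algorithms of [2, 4] and their primal-dual reading in [9]. They act on the "branchy" graphs of Bar-Yehuda et al. [3]. Dissolving vertices in independent rounds is tree contraction in the sense of Miller and Reif [21].

Nested compressed instances appear in Eppstein's offline algorithm for minimum spanning trees [13]. They also appear in the dynamic approximation schemes of Korhonen et al. [19], who undo the compression along the ancestors of an updated vertex, as we do. Lazy rebuilding of a dual solution by levels is used for dynamic set cover in [7]. Section 8 combines the degree-based approximation of Fomin et al. [14], parallel reduction in the style of [8], and the well-linked clusters of [18].

## 2 Overview

**The static algorithm.** Contract the ferns of the graph, so that few vertices of degree at most 2 remain. Lower the weight of every remaining vertex at a rate roughly equal to its degree. When a weight reaches zero, move that vertex to a list $Z$ and repeat. At the end, scan $Z$ backwards and discard the vertices that are not needed.

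With each step we associate a number $\beta$, proportional to the size of the contracted graph. The weight of an optimal solution falls at rate at least $\beta$, and the weight of an inclusion-minimal solution falls at rate at most $2\beta$. This gives the factor 2.

**Stability.** Suppose $B$ edges change after a step was made. The Discount Lemma shows that both rates move by only $O(B)$. Hence a step made on a contracted graph of size $N$ remains almost correct for $\Theta(\varepsilon N)$ updates, even though the optimum itself may change drastically.

The backward scan is not stable in this sense. One heavy vertex entering the solution can make many light vertices unnecessary. We therefore maintain only the forward part of the algorithm, which already determines the estimate $\lambda$. The backward scan is used in the analysis and in $\mathsf{Report}$.

**Layers.** We cut the run of the algorithm into $L=O(\log n)$ layers. Layer $i$ ends when the contracted graph has size $N_i=2^{L-i}$. It can be recomputed from layer $i-1$ in time $O(N_i\log n)$, and it tolerates $\Theta(\varepsilon N_i)$ updates. So each layer costs polylogarithmic time per update.

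**Passing updates through the layers.** In [20], a layer turns each update into a bounded number of updates for the next layer. Over logarithmically many layers, such a blow-up would be polynomial. We instead record the contractions of all layers in one structure of logarithmic depth. To bring back the ends of an updated edge, it then suffices to undo $O(\log n)$ contractions in total. This is the Dissolution Lemma. Finally, the Rebuilding Lemma schedules the recomputations so that the time bound holds for every single update.

## 3 Preliminaries

For a function $f$ on vertices we write $f(S)=\sum_{v\in S}f(v)$. Arithmetic on weights takes unit time. Remark 4.4 explains how to work with integers only.

**Multigraphs.** The input graph is simple, but the graphs derived from it may have loops and parallel edges. A loop adds 2 to the degree. Loops and pairs of parallel edges count as cycles. For a multigraph $H$ with $c(H)$ components, put
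$$\|H\|=|V(H)|+|E(H)|,\qquad \mathrm{ex}(H)=|E(H)|-|V(H)|,\qquad \mu(H)=\mathrm{ex}(H)+c(H).$$
We often use the identity $\sum_v(\deg v-2)=2\,\mathrm{ex}(H)$.

The *core* of $H$ is what remains after repeatedly deleting vertices of degree at most 1. It maximizes $\mathrm{ex}$ over all subgraphs of $H$. Indeed, such deletions never decrease $\mathrm{ex}$, and by the identity, $\mathrm{ex}$ is monotone on subgraphs of minimum degree at least 2.

Let $F\subseteq V(H)$. A *private cycle* of $v\in F$ is a cycle that meets $F$ exactly in $v$. A vertex of $F$ without a private cycle is *redundant*.

**Representations.** Let $J$ be a graph with vertex weights $r$. A multigraph $H$ with $V(H)\subseteq V(J)$ *represents* $(J,r)$ if:

- $J$ arises from $H$ by subdividing each edge $e$ into a path $P_e$ (closed if $e$ is a loop), and then repeatedly adding a vertex of degree at most 1; and
- every internal vertex of $P_e$ weighs at least as much as the lighter end of $e$.

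The *fern* of $e$ is the set consisting of the internal vertices of $P_e$ and the vertices of the trees hanging from them. The cycles of $H$ correspond bijectively to those of $J$, and $\mu(H)=\mu(J)$.

A vertex $v$ of $H$ is *dissolvable* if it has degree at most 1, or if it has degree 2, no loop, and a neighbor $u$ with $r(u)\le r(v)$. To *dissolve* $v$, delete it and, if it had degree 2, join the other ends of its two edges by a new edge.

It is immediate that each of the following operations preserves a representation:

- dissolving a dissolvable vertex of $H$;
- lowering $r$ on a vertex of $H$;
- deleting a vertex of $H$ from both $H$ and $J$.

**Petals and rates.** Let $K$ be a multigraph of minimum degree at least 2. A *petal* is a cycle with at most one vertex of degree above 2; these are the semidisjoint cycles of [2]. A degree-2 vertex of a petal lies on no other cycle, so petals are pairwise edge-disjoint. Let $s(K)$ be the number of petals, and define
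$$\beta(K)=\mathrm{ex}(K)+s(K),\qquad a_K(v)=\deg_K v-1+|\{\text{petals containing }v\}|.$$
We set $a_K(v)=0$ for $v\notin V(K)$. We call $K$ *clean* if no two distinct vertices of degree 2 are adjacent. A petal of a clean multigraph has at most two vertices.

**Persistent dictionaries.** We store sets, functions and adjacency lists in balanced search trees with path copying [12]. An operation takes worst-case time $O(\log n)$ and leaves all older versions intact. In particular, a snapshot takes constant time.

## 4 Main lemmas and proof strategy

A *state* for $G$ consists of a list $Z$ of vertices, *residual weights* $r$ with $0\le r\le w$, a number $\Lambda$, and a multigraph $H$ representing $(G-Z,r)$. Its *size* is $\|H\|$. In the *trivial* state, $Z$ is empty, $r=w$, $\Lambda=0$ and $H=G$.

The proof of Theorem 1.1 rests on three lemmas, proved in Sections 5–7. The first provides the operations on states.

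**Lemma 4.1 (Dissolution Lemma).** *States derived from a trivial state can be stored so that the following operations are supported.*

1. *Lower $r$ on a vertex of $H$, or move a vertex of $H$ to $Z$. This takes time $O(\log n)$, plus $O(\log n)$ per edge removed from $H$.*
2. *$\mathsf{Compact}(N)$: given that $\|H\|\le4N$ and $\mu(H)\le N/28$, reduce the size to at most $N$. This takes time $O(\|H\|\log n)$.*
3. *$\mathsf{Advance}$: apply an edge insertion or deletion to $G$. If the history of the state contains at most $L$ calls to $\mathsf{Compact}$, where $L\ge1$, this takes time $O(L\log n)$ and increases the size by at most $400L+1$.*

*Operations 2 and 3 do not change $Z$, $r$ or $\Lambda$. Operation 3 keeps a trivial state trivial.*

The second lemma states that a step of the static algorithm remains useful after the graph changes.

**Lemma 4.2 (Discount Lemma).** *Let $K$ be clean and represent $(J_0,r)$. Let $J$ be a graph on the same vertex set as $J_0$ that differs from it in at most $B$ edges. Then:*

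1. *some feedback vertex set $F$ of $J$ of minimum $r$-weight satisfies $a_K(F)\ge\beta(K)-4B$;*
2. *every $F\subseteq V(J)$ with at most $q$ redundant vertices in $J$ satisfies $a_K(F)\le2\beta(K)+8B+2q$;*
3. *$a_K(V(K))\le7\beta(K)$ and $\mu(K)\le2\beta(K)$.*

The third lemma is a multilevel form of the global rebuilding of Overmars and van Leeuwen [23]. We state it for an abstract notion of state, because we use it again in Section 8. Time is counted in updates.

**Lemma 4.3 (Rebuilding Lemma).** *Let $N_i=2^{L-i}N_L$ for $0\le i\le L$. Suppose that states are stored persistently and satisfy the following.*

- *The trivial state always has size at most $N_0$.*
- *$\mathsf{Advance}$ takes time $O(\Delta\log n)$, increases the size by at most $\Delta$, and keeps trivial states trivial.*
- *An operation $\mathsf{Shrink}_i$ turns a state of size at most $4N_i$ into one of size at most $N_i$, in time $O(N_i\log n)$.*

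*Let $\kappa>\max(2\Delta,N_L)$. Then, with worst-case update time $O(L\kappa\log n)$, one can provide at every time $t$ states $\sigma_0,\dots,\sigma_L$ and times $t_0\le\dots\le t_L=t$ such that:*

- *$\sigma_0$ is the trivial state of time $t_0$;*
- *$\sigma_i$ arises from $\sigma_{i-1}$ by advancing it to time $t_i$ and applying $\mathsf{Shrink}_i$; and*
- *$t-t_i\le4N_i/\kappa$.*

*Initialization consists of one call to each $\mathsf{Shrink}_i$.*

We now derive the main theorem from these lemmas.

*Proof of Theorem 1.1.* Put $\delta=\varepsilon/32$.

**Peeling.** The procedure $\mathsf{Peel}(\theta)$ makes a scratch copy $K$ of $H$ and repeats the following.

1. Make $K$ clean: repeatedly dissolve a vertex of degree at most 1, or the heavier of two adjacent vertices of degree 2.
2. If $\beta(K)\le\theta$, stop.
3. Choose $z\in V(K)$ minimizing $y=r(z)/a_K(z)$. Subtract $y\cdot a_K$ from $r$ and add $y\beta(K)$ to $\Lambda$. Append $z$ to $Z$, deleting it from $K$ and $H$.

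We call an execution of item 3 a *step*. Throughout, both $K$ and $H$ represent $(G-Z,r)$.

The procedure runs in time $O(\|H\|\log n)$. It makes $O(\|H\|)$ elementary changes to $K$, and each of them alters $O(1)$ rates and petals. We keep the sum of the values $y$ as a clock, and store in a priority queue the clock value at which each residual weight would reach zero. A residual weight is written back when its vertex leaves $K$ or the procedure ends.

**The data structure.** Let $N_i=2^{L-i}$, where $L=\lceil2\log_2n\rceil$. The operation $\mathsf{Shrink}_i$ runs $\mathsf{Peel}(N_i/56)$ and then $\mathsf{Compact}(N_i)$. The second call is legal, because after peeling, Lemma 4.2(3) gives $\mu(H)=\mu(K)\le N_i/28$.

Apply Lemma 4.3 with $\Delta=400L+1$ and $\kappa=2\Delta+\lceil224/\delta\rceil$. This gives the stated update and initialization times. We output the list $Z$ of $\sigma_L$, and $\lambda=(1-4\delta)\Lambda$. As $\sigma_L$ is current and has size at most 1, its multigraph has no edges. So $G-Z$ is a forest.

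**Lower bound.** Let $G$ be the current graph, and number the steps in the history of $\sigma_L$ by $j=1,\dots,|Z|$. Let $z_j,y_j,a_j,\beta_j$ be the objects used in step $j$, and let $r_j$ be the residual weights before it. Put $J_j=G-\{z_1,\dots,z_{j-1}\}$.

If step $j$ was made by $\mathsf{Shrink}_i$, then $\beta_j>N_i/56$. The graph represented at that moment differs from $J_j$ in at most
$$B_j:=t-t_i\le 4N_i/\kappa\le\delta\beta_j$$
edges. Let $F$ be the solution for $(J_j,r_j)$ given by Lemma 4.2(1). Then
$$\mathrm{fvs}(J_j,r_j)=y_ja_j(F)+r_{j+1}(F)\ge(1-4\delta)\,y_j\beta_j+\mathrm{fvs}(J_{j+1},r_{j+1}).$$
Summing over $j$ gives
$$\mathrm{fvs}(G,w)\ge(1-4\delta)\Lambda=\lambda.\tag{1}$$

**Upper bound.** Every vertex of $Z$ has residual weight zero. Therefore
$$w(S)=\sum_jy_ja_j(S)\qquad\text{for all }S\subseteq Z.\tag{2}$$
By Lemma 4.2(3) and (1), $w(Z)\le7\Lambda\le8\,\mathrm{fvs}(G,w)$.

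Now consider the backward scan. Put $S_{|Z|+1}=\emptyset$. Let $S_j=S_{j+1}$ if this set meets all cycles of $J_j$, and let $S_j=S_{j+1}\cup\{z_j\}$ otherwise. Then $S_j$ is a feedback vertex set of $J_j$.

If $z_j$ is added, it lies on a cycle of $J_j$ that avoids $S_{j+1}$. This cycle also avoids $z_1,\dots,z_{j-1}$, so it remains private for the rest of the scan. Hence no $S_j$ has a redundant vertex in $J_j$. Since $a_j(S_1)=a_j(S_j)$, Lemma 4.2(2) and (2) give
$$\mathrm{fvs}(G,w)\le w(S_1)\le(2+8\delta)\Lambda\le(2+\varepsilon)\lambda .$$

**Reporting.** Let $i$ be the largest index with $N_i\ge56|Z|/\delta$, or $i=0$ if there is none. Then $N_i=O(\delta^{-1}(|Z|+1))$. Let $Z^{\rm old}$ be the list of $\sigma_i$; it is a prefix of $Z$.

Advance a snapshot of $\sigma_i$ to the current time. This yields a multigraph $H$ of size at most $3N_i$. Run $\mathsf{Peel}(0)$, and let $Z^{\rm new}\subseteq V(H)$ be the vertices it appends. By Lemma 4.2(3), the graph that remains is a forest.

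Perform the backward scan on $Z^{\rm new}$ only, obtaining a set $S'$, and return $S=Z^{\rm old}\cup S'$. The cycles of $G-Z^{\rm old}$ correspond to those of $H$, so the scan can be done in $H$ with a union-find structure. The total time is $O(N_i\log n)$.

The relations (1) and (2) hold for this new history, with its own total $\Lambda'$. We apply Lemma 4.2(2) to each of its steps.

- For a new step, we may take $B=q=0$.
- For an old step $j$, the vertices of $S'$ still have private cycles, so only those of $Z^{\rm old}$ can be redundant. Their number is at most $|Z|\le\delta N_i/56\le\delta\beta_j$.

Consequently
$$w(S)\le(2+10\delta)\Lambda'\le\frac{2+10\delta}{1-4\delta}\,\mathrm{fvs}(G,w)\le(2+\varepsilon)\,\mathrm{fvs}(G,w).\qquad∎$$

**Remark 4.4.** For integer weights, fractions can be avoided. Multiply $w$ by $\lceil2n/\delta\rceil$ and round every $y$ down. Since $a_K(z)\le2n$, a vertex $z$ then enters $Z$ with residual weight at most $\delta w(z)$. Inequality (1) is unaffected, and the upper bounds grow by a factor $1/(1-\delta)$. Taking $\delta=\varepsilon/64$ absorbs this loss.

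## 5 Dissolution Lemma

We first describe the stored information, and then implement the three operations of Lemma 4.1.

### 5.1 Rounds

Every vertex $v$ of $G-Z$ has a *round* $\tau(v)\in\{1,2,\dots\}\cup\{\infty\}$. We call $v$ *present* if $\tau(v)=\infty$, and *hidden* otherwise. Let $J^0=G-Z$, and let $J^p$ arise from $J^{p-1}$ by dissolving all vertices of round $p$. We keep three invariants.

- **(A)** The vertices of round $p$ are pairwise nonadjacent and dissolvable in $J^{p-1}$, with respect to the current weights $r$.
- **(B)** $H$ is the multigraph obtained after all finite rounds.
- **(C)** Every hidden vertex $v$ stores a list of at most two vertices. The entries outside $Z$ are the neighbors of $v$ in $J^{\tau(v)-1}$, with multiplicity. We call them the *anchors* of $v$.

By (A) and (B), $H$ represents $(G-Z,r)$. In the trivial state all vertices are present.

The following observation is used twice below. *An edge between present vertices has no influence on the edges at hidden vertices in any later round.* Indeed, such an edge takes part in no dissolution and simply survives into $H$.

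Operation 1 preserves the invariants. Lowering the weight of a present vertex cannot make a hidden vertex non-dissolvable. Moving a present vertex $z$ to $Z$ replaces every $J^p$ by $J^p-z$. A hidden vertex anchored at $z$ then has degree at most 1 in its round, so it is still dissolvable.

### 5.2 Compaction

**Claim 5.1.** *If $H$ has $x$ dissolvable vertices, then $\|H\|\le14\mu(H)+11x$.*

*Proof.* Write $\mu=\mu(H)$, and let $n_d$ be the number of vertices of degree $d$. Since $n_0\le c(H)$,
$$\sum_{\deg v\ge3}(\deg v-2)=2\mu-2c(H)+n_1+2n_0\le2\mu+x.$$
So at most $6\mu+3x$ edges have an end of degree at least 3. At most $\mu$ edges are loops. Any other edge joins two distinct vertices of degree at most 2, and one of them is dissolvable. There are at most $2x$ such edges. Thus $|E(H)|\le7\mu+5x$.

Vertices that are not dissolvable have degree at least 2, so $|V(H)|\le x+|E(H)|$. The claim follows. ∎

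$\mathsf{Compact}(N)$ repeats the following while $\|H\|>N$. It greedily picks a maximal independent set of dissolvable vertices, gives them a new round number, records their anchors, and dissolves them. The invariants are clearly kept, and $\mu(H)$ does not change.

By Claim 5.1 we have $x\ge\|H\|/22$ in each iteration. Dissolvable vertices have degree at most 2, so the independent set has at least $\|H\|/66$ elements. As $(65/66)^{100}<1/4$, at most 100 rounds are created. Each takes time $O(\|H\|\log n)$.

### 5.3 Edge updates

Suppose $v$ is hidden and all its anchors are present. To *restore* $v$, set $\tau(v)=\infty$ and add $v$ to $H$ with edges to its anchors. If there are two anchors, counted with multiplicity, also remove one edge joining them.

From the former round of $v$ onwards, this changes only edges between present vertices. By the observation in Section 5.1, the invariants are kept. The size grows by at most 2.

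To *expose* a hidden vertex, we recursively expose its hidden anchors and then restore it.

**Claim 5.2.** *Exposing a vertex restores at most one vertex of each round.*

*Proof.* Let $X(v)$ be the set of vertices restored when $v$ is exposed. The anchors of $v$ have larger rounds than $v$. By induction, it suffices to show that $X(v)$ equals $\{v\}$, or $\{v\}\cup X(u)$ for a single anchor $u$.

This is clear unless $v$ has two distinct hidden anchors $u$ and $u'$. In that case dissolving $v$ creates the edge $uu'$, which exists until one of its ends is dissolved. By (A) the two rounds differ, say $\tau(u)<\tau(u')$. Then $u'$ is an anchor of $u$, so $X(u')\subseteq X(u)$. ∎

To advance by an update of an edge $uv$, we do nothing if $u$ or $v$ lies in $Z$. Otherwise we expose both ends, and insert or delete one edge $uv$ in $H$. By the observation, this is exactly the effect of the update on $J^0$, carried through all rounds.

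There are at most $100L$ rounds. So the operation takes time $O(L\log n)$ and increases the size by at most $400L+1$. This proves Lemma 4.1. ∎

## 6 Discount Lemma

We begin with the static inequality. It is a variant of the bound on minimal solutions in [2, 4, 9]. The petal term in $a_K$ lets us treat semidisjoint cycles together with the rest of the graph. This matters here, because a separate step for one such cycle could be invalidated by a single update.

**Lemma 6.1.** *Let $C$ have minimum degree at least 2, and let $F\subseteq V(C)$ have at most $q$ redundant vertices. Then $a_C(F)\le2\beta(C)+2q$.*

*Proof.* Fix a private cycle for each non-redundant vertex of $F$. These cycles are distinct, so at most $s(C)$ of them are petals. Each of the others is not a loop, and all its vertices outside $F$ lie in one component $T$ of $C-F$. Assign it to $T$.

Let $j_T$ be the number of cycles assigned to $T$, and put $d_T=\sum_{v\in T}(\deg_Cv-2)\ge0$. We claim that $j_T\le d_T$.

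- If $j_T=1$, then $T$ has a vertex of degree at least 3, because the assigned cycle is not a petal.
- If $j_T\ge2$, then $T$ is connected and sends at least $2j_T$ edges to $F$. So $d_T\ge2j_T-2\ge j_T$.

Hence $|F|\le q+s(C)+\sum_{v\notin F}(\deg_Cv-2)$, and therefore
$$\sum_{v\in F}(\deg_Cv-1)=|F|+\sum_{v\in F}(\deg_Cv-2)\le2\,\mathrm{ex}(C)+s(C)+q.\tag{3}$$

Next, suppose a petal $Q$ contains at least two vertices of $F$. All but at most one of them have degree 2. These lie on no other cycle, so they are redundant. It follows that $\sum_Q|F\cap V(Q)|\le s(C)+q$, where the sum is over all petals. Adding this to (3) proves the lemma. ∎

*Proof of Lemma 4.2.*

**Part 1.** Call an edge $e$ of $K$ *spoiled* if some edge in which $J$ and $J_0$ differ lies on $P_e$ or has an end in the fern of $e$. At most $2B$ edges are spoiled.

Suppose $e$ is not spoiled and has a nonempty fern. In $J$, this fern still induces a tree, attached to the rest of the graph only by the two end edges of $P_e$. So every cycle of $J$ through an internal vertex of $P_e$ contains both ends of $e$.

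Take a feedback vertex set of $J$ of minimum $r$-weight. For every unspoiled $e$, replace each of its vertices in the interior of $P_e$ by the lighter end of $e$. The resulting set $F$ is again an optimal solution.

Let $K'$ be $K$ without the spoiled edges, and let $F_K=F\cap V(K)$. Every cycle of $K'$ corresponds to a cycle of $J$, which $F$ can meet only in $V(K)$. So $K'-F_K$ is a forest, and
$$|E(K)|-2B\le|E(K')|\le\sum_{v\in F_K}\deg_Kv+|V(K)|-|F_K|.$$
That is, $\sum_{v\in F_K}(\deg_Kv-1)\ge\mathrm{ex}(K)-2B$.

As petals are edge-disjoint, at least $s(K)-2B$ of them lie in $K'$, and $F_K$ meets each of these. Altogether $a_K(F)\ge\beta(K)-4B$.

**Part 2.** Let $C_0$ be the core of $J_0$. It is a subdivision of $K$, so it has the same value of $\mathrm{ex}$, and its petals correspond to those of $K$. Let $C$ be the core of $J_0\cup J$. Then $C_0\subseteq C$.

Since cores maximize $\mathrm{ex}$, we have $\mathrm{ex}(C)\le\mathrm{ex}(K)+B$. A petal of $C$ either is a petal of $C_0$ or contains an edge outside $J_0$. So $s(C)\le s(K)+B$, and hence $\beta(C)\le\beta(K)+2B$.

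By the degree identity, at most $2B$ vertices have degree 2 in $C_0$ and larger degree in $C$. Every petal of $C_0$ that is not a petal of $C$ contains such a vertex, and no two petals share one. So there are at most $2B$ such petals. Each contributes at most 2 to $a_K(F)$, because $K$ is clean. Every other contribution to $a_K(F)$ is also counted by $a_C$. Thus
$$a_K(F)\le a_C(F\cap V(C))+4B.$$
All cycles of $J$ lie in $C$, so $F\cap V(C)$ has at most $q$ redundant vertices in $C$. Lemma 6.1 now gives $a_K(F)\le2\beta(K)+8B+2q$.

**Part 3.** Write $x=\mathrm{ex}(K)$ and $s=s(K)$. There are at most $2x$ vertices of degree at least 3, and their degrees sum to at most $6x$. A loopless vertex of degree 2 sends both its edges to these vertices, so there are at most $3x$ such vertices. Every remaining vertex forms a component with a single loop; let $\ell$ be their number. The sizes of the petals sum to at most $2s-\ell$. Therefore
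$$a_K(V(K))\le 2x+|V(K)|+2s-\ell\le7x+2s\le7\beta(K).$$
Each component either has positive $\mathrm{ex}$ or is a single loop. Hence $c(K)\le x+s$, and $\mu(K)\le2\beta(K)$. ∎

## 7 Rebuilding Lemma

*Proof of Lemma 4.3.* We keep a log of the updates. Put $p_i=\lfloor N_i/\kappa\rfloor$. Call a layer $i\ge1$ *slow* if $p_i\ge1$, and *fast* otherwise. The slow layers precede the fast ones, and layer $L$ is fast.

Every layer has one *published* state. Layer 0 always publishes the current trivial state. At time 0, the other published states are computed in order.

A slow layer $i$ starts a job at every time $t'$ divisible by $p_i$. The job takes a snapshot of the state published by layer $i-1$, advances it to time $t'$, and applies $\mathsf{Shrink}_i$. Its work is spread over the next $p_i$ updates, and then its result is published. The fast layers perform the same job completely after every update, in increasing order of $i$.

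Each result keeps a pointer to the state from which it was derived. The states $\sigma_L,\dots,\sigma_0$ are found by following these pointers from the state published by layer $L$.

The state published by layer $i$ is always at most $2p_i$ updates old. So a job of layer $i$ advances its input by at most $2p_{i-1}$ updates. After this, the size is at most
$$N_{i-1}+2p_{i-1}\Delta\le2N_{i-1}=4N_i,$$
as $\mathsf{Shrink}_i$ requires. Moreover, $t-t_i\le\sum_{j\ge i}2p_j\le4N_i/\kappa$.

A job of layer $i$ takes time $O(N_i\log n)$. For a slow layer we have $p_i\ge N_i/(2\kappa)$, so this is $O(\kappa\log n)$ per update. The fast layers have $N_i<\kappa$, so together they take time $O(\kappa\log n)$. By persistence, no job disturbs another. ∎

## 8 Planar $\mathcal F$-Deletion

We now prove Theorem 1.3. By the Grid Minor Theorem [26], the $\mathcal F$-minor-free graphs have treewidth at most some $\eta$. All hidden constants in this section depend on $\mathcal F$. We replace ferns by clusters with a bounded boundary, and set
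$$h=3(4\eta+5),\qquad g=4^h+1,\qquad\gamma=\frac1{32gh}.$$

A *separation* of a graph is a pair $(X,Y)$ of sets covering its vertices, with no edge between $X\setminus Y$ and $Y\setminus X$. Its *order* is $|X\cap Y|$. It *balances* a set $W$ if $|W\setminus X|$ and $|W\setminus Y|$ are both at most $\frac23|W|$.

We use two standard facts [25], [11, Section 7.6]. In a graph of treewidth at most $\eta$, every vertex set is balanced by a separation of order at most $\eta+1$. Conversely, a graph with this property has treewidth at most $4(\eta+1)$.

### 8.1 Clusters

A *state* now consists of a set $Z$, residual weights $r\colon V(G)\to[0,1]$, and a rooted forest whose leaves are the vertices and the edges of $G$. Each node has at most $3g$ children. For a node $C$, let $G_C$ be the graph formed by the leaves below $C$, with the vertices of $Z$ removed.

Each node has a *boundary* $\partial C\subseteq V(G_C)$ of size at most $h$. The other vertices of $G_C$ are *interior*, and a leaf has no interior vertices. We require:

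- **(D)** if $v$ is interior to $C$, then all leaves containing $v$ lie below $C$; and
- **(E)** every separation $(X,Y)$ of $G_C$ has order at least $\min(|\partial C\cap X|,|\partial C\cap Y|)$.

Condition (E) is the well-linkedness used by Korhonen [18]. Claims 8.1 and 8.2 adapt his arguments.

The *size* of a state is the sum of $1+|\partial C|$ over all roots $C$. In the trivial state, $Z=\emptyset$, $r\equiv1$, and all leaves are roots.

A boundary vertex $z$ of a root may be moved to $Z$. By (D) and the construction below, it is interior to no node. Condition (E) survives, because $z$ can be added to both sides of any separation.

To advance by an insertion of $uv$, remove all proper ancestors of the leaves $u$ and $v$, and add a leaf for the edge. To advance by a deletion, remove the leaf of the edge and its ancestors. Both operations keep (D) and (E). The forest will have height $O(L)$, so they increase the size by $O(L)$.

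**Claim 8.1.** *Let $\mathcal A$ be a family of roots, and let $(X,Y)$ be a separation of $\bigcup_{C\in\mathcal A}G_C$. There is a separation $(X',Y')$ of no larger order such that each $G_C$ lies within $X'$ or within $Y'$. Moreover, every boundary vertex in $X$ lies in $X'$, and every boundary vertex in $Y$ lies in $Y'$.*

*Proof.* Process the roots one by one. By (E) and symmetry, assume that $|X\cap Y\cap V(G_C)|\ge|\partial C\cap Y|$. Add $V(G_C)$ to $X$, and remove the interior of $C$ from $Y$. By (D), the result is a separation, and the roots processed earlier are unaffected. The order does not grow. ∎

For a family $\mathcal A$ of roots, let $V(\mathcal A)$ be the union of their boundaries. Let $\partial\mathcal A$ consist of the vertices of $V(\mathcal A)$ that also lie in the boundary of a root outside $\mathcal A$. To *merge* $\mathcal A$ is to give its members a common parent with boundary $\partial\mathcal A$. This keeps (D).

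**Claim 8.2.** *If $|\partial\mathcal A|\le h$ and $|\mathcal A|>2^h$, then $\mathcal A$ has a subfamily of at least two roots, with boundary of size at most $h$, whose merge satisfies (E).*

*Proof.* Consider a bipartition $(\mathcal A_1,\mathcal A_2)$ of $\mathcal A$, and put $V_i=V(\mathcal A_i)$. Call it *sparse* if $|V_1\cap V_2|<|\partial\mathcal A\cap V_i|$ for $i=1,2$. In that case
$$|\partial\mathcal A_1|\le|\partial\mathcal A\setminus V_2|+|V_1\cap V_2|<|\partial\mathcal A|,$$
and likewise for $\mathcal A_2$. So splitting recursively along sparse bipartitions ends with at most $2^h$ families. One of them, say $\mathcal B$, has at least two roots.

Suppose a separation $(X,Y)$ violates (E) for the merge of $\mathcal B$. By Claim 8.1, we may assume that $\mathcal B$ has a bipartition with $V_1\subseteq X$ and $V_2\subseteq Y$. Every vertex of $(\partial\mathcal B\cap X)\setminus V_1$ lies in $X\cap Y$ but not in $V_1\cap V_2$. Hence
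$$|\partial\mathcal B\cap V_1|-|V_1\cap V_2|\ge|\partial\mathcal B\cap X|-|X\cap Y|>0.$$
The same holds for $V_2$. So the bipartition is sparse, a contradiction. ∎

### 8.2 Finding many merges

A *piece* is a family $\mathcal A$ of at most $2g$ roots with $|\partial\mathcal A|\le h$ that is connected through shared vertices outside $\partial\mathcal A$. Distinct pieces with the same boundary are disjoint. A *bundle* is a union of pieces with a common boundary that has more than $2^h$ roots. Claim 8.2 applies to every bundle.

Let $M$ be the number of roots. A vertex through which a piece is connected lies in at most $2g$ roots, so all pieces can be listed in time $O(M\log n)$. Sort them by boundary. In each class, repeatedly collect pieces with no used root until they form a bundle, and mark its roots as used. This gives disjoint bundles of at most $3g$ roots each, such that no bundle consists of unused roots.

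**Claim 8.3.** *Let $M\ge32g$. Suppose that after discarding at most $\gamma M$ roots, the union of the graphs $G_C$ over the remaining roots has treewidth at most $\eta$. Then the procedure finds at least $M/(48g^2)$ bundles.*

*Proof.* Let $\Gamma$ be the graph obtained by making the boundary of each remaining root a clique. By Claim 8.1, every vertex set of $\Gamma$ is balanced by a separation of $\Gamma$ of order at most $\eta+1$. So $\Gamma$ has a tree decomposition with bags of size at most $4\eta+5$. We may take it rooted and binary, with each remaining root placed at its own leaf, whose bag contains the boundary of that root.

Going bottom-up, cut off a subtree as soon as it holds at least $g$ roots. Every resulting part holds fewer than $2g$ roots, so there are at least $M/(4g)$ parts. All but the topmost hold at least $g$ roots. The parts form a tree, so at least half of them have at most three neighbors. Such a part shares at most $h$ vertices with the other parts.

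Ignore a part if one of its unshared vertices lies in the boundary of a discarded root. This affects at most $h\gamma M$ parts. We are left with at least
$$\frac M{8g}-1-h\gamma M\ge\frac M{16g}$$
disjoint families. Each has between $g$ and $2g$ roots and a boundary of size at most $h$.

Such a family splits into pieces with at most $2^h$ different boundaries. As $g>4^h$, it contains a bundle, and hence a used root. Each bundle found has at most $3g$ roots, so the claim follows. ∎

### 8.3 Conclusion of the proof

**The data structure.** Take $N_L=32g(h+1)$, and take $L=O(\log n)$ large enough that $N_0$ bounds the size of the trivial state. While the size exceeds $N_i$, the operation $\mathsf{Shrink}_i$ searches for bundles and performs one of the following rounds. Note that $M>N_i/(h+1)\ge32g$ at this point.

- *Merging round.* If at least $M/(48g^2)$ bundles were found, merge in each of them a subfamily given by Claim 8.2.
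- *Charging round.* Otherwise, let $d(v)$ be the number of roots whose boundary contains $v$. Sort the vertices with $d(v)>0$ by increasing $r(v)/d(v)$. Take the shortest prefix $P$ with $d(P)\ge\gamma M/3$, and let $y$ be the ratio of its last vertex. Lower each $r(v)$ by $\min(r(v),y\,d(v))$, and move $P$ to $Z$.

The prefix $P$ exists. Otherwise more than half of the roots would have an empty boundary. All but $2^h$ of those would be used by the search, and the round would be a merging round.

Every round lowers the size by $\Omega(N_i)$, so $\mathsf{Shrink}_i$ has $O(1)$ rounds. It therefore takes time $O(N_i\log n)$, and the forest has height $O(L)$. Apply Lemma 4.3 with some $\kappa=O(L)$ that also satisfies $\kappa\ge24(h+1)/\gamma$. The update time is $O(\log^3n)$.

**The size of $Z$.** Let $S$ be an optimal solution in the current graph $G$, and let $k=|S|$. Consider the rounds in the history of $\sigma_L$. Call a round *early* if $k\le\gamma M/6$ holds in it and in all previous rounds.

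Take an early charging round. By the choice of $\kappa$, at most $\gamma M/6$ updates have occurred since it. Discard each root $C$ for which $G_C$ contains a vertex of $S$ or an edge that has since been deleted. At most $d(S)+k+\gamma M/6$ roots are discarded, and the others form a subgraph of $G-S$. By Claim 8.3, more than $\gamma M$ roots are discarded. Hence $d(S)>2\gamma M/3$.

The vertices that precede the last vertex of $P$ have total degree below $\gamma M/3$. Every other vertex $v$ loses exactly $y\,d(v)$. So $S$ loses weight at least $y\gamma M/3$, while all vertices together lose at most $yhM$.

Over all rounds, $S$ loses at most $k$, and each vertex moved to $Z$ has lost 1. Hence at most $3hk/\gamma$ vertices enter $Z$ in early rounds.

Suppose the first round that is not early belongs to layer $i$. Then $N_i=O(k)$. Moving a vertex to $Z$ lowers the size, so layer $j$ moves at most $4N_j$ vertices. Layers $i,\dots,L$ thus contribute $O(k)$ vertices, and $|Z|=O(k)$.

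**Solving the rest.** As in [20], we annotate the contracted parts with logical types. Being $\mathcal F$-minor-free is expressible in $\mathsf{MSO}_2$. For a fixed quantifier rank and boundary size there are finitely many types of boundaried graphs, and they compose effectively under gluing and under forgetting boundary vertices [10].

When a node $C$ is created, we compute a table for it. The table is indexed by a set $D\subseteq\partial C$ and a type $\alpha$. It stores the least number of interior vertices whose removal from $G_C-D$ gives type $\alpha$. This takes constant time, given the tables of the children and the membership of their boundary vertices in $Z$.

A table never needs to be changed. Vertices of $G_C$ that later enter $Z$ are boundary vertices, so we just use the entries in which $D$ contains them.

The state $\sigma_L$ has $O(1)$ roots, so their tables yield $\mathrm{opt}_{\mathcal F}(G-Z)$. We output $|Z|+\mathrm{opt}_{\mathcal F}(G-Z)$. This is the size of a feasible solution, and it is at most $|Z|+k=O(k)$. This proves Theorem 1.3. ∎
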